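\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\UU}{\mathbb U}
\newcommand{\EX}{\mathbb E}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\rh}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\nn}{\mathbf n}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\nabla\cdot}
\newcommand{\step}[1]{\medskip\textbf{Step~#1.}}

\title[Entropy solutions of the isentropic Euler equations]
{Global entropy solutions of the multi-dimensional isentropic Euler equations}
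\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every initial datum of finite energy, vacuum included, the isentropic Euler
equations on the torus of dimension $d=2,3$ with $1<\gamma\le1+2/d$ have a
global weak solution that satisfies the local energy inequality, the cubic
energy flux being read as a principal value. For some data the principal value
cannot be avoided. It is not needed at any positive time if the datum contains
an arbitrarily small flat piece of a shock or slip line. We also construct
bounded entropy solutions of all two-dimensional Riemann problems whose planar
waves are free of vacuum and are not all rarefactions.
\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem for the isentropic Euler system
\begin{equation}\label{E:IEE}
 \partial_t\rh+\dv m=0,\qquad \partial_tm+\dv F(V)=0,\qquad
 F(V):=\rh u\otimes u+P(\rh)\one,
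\end{equation}
for the state $V=(\rh,m)$, with density $\rh\ge0$ and momentum $m=\rh u$. In
vacuum we put $u:=0$. The gas is polytropic, with internal energy
$U(\rh)=\kappa\rh^\gamma$ and pressure $P=(\gamma-1)U$. Energy density and energy
flux are
\[
 E(V):=\tfrac12\rh|u|^2+U(\rh),\qquad Q(V):=\big(E(V)+P(\rh)\big)u,
\]
and the entropy condition is the local energy inequality
\begin{equation}\label{E:ED}
 \partial_tE(V)+\dv Q(V)\le0 .
\end{equation}
Except in Theorem~\ref{T:RIEMANN}, we work on $\T^d=\R^d/\mathbb Z^d$ and assume
\begin{equation}\label{E:GAMMA}
 d\in\{2,3\},\qquad 1<\gamma\le1+2/d .
\end{equation}
This is the range of $\gamma$ given by kinetic theory. We write $V_t:=V(t,\cdot)$
and $\E[V]:=\int E(V)\,dx$. An \emph{initial datum} is any $\bar V$ with
$\bar E:=\E[\bar V]<\infty$, normalized to have mass one. A \emph{weak solution}
is a weakly continuous curve $t\mapsto V_t\in L^\gamma\times
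L^{2\gamma/(\gamma+1)}$, $t\ge0$, that satisfies \eqref{E:IEE} in distributions,
$V_0=\bar V$, and $\E[V_t]\le\bar E$ for all $t$.

In one space dimension, compensated compactness produces global solutions of
\eqref{E:IEE}, \eqref{E:ED} for large data \cite{DiPerna,LPS}, even if only the
energy is finite \cite{LW}. In several dimensions, convex integration
\cite{DLS1,DLS2} yields infinitely many such solutions for particular data, among
them planar Riemann data \cite{CDK,KS,Horimoto}. Dense sets of data were obtained
by Chen, Vasseur and Yu \cite{CVY} for the integrated energy inequality, by
Chiodaroli and Feireisl \cite{CF} for \eqref{E:ED} on short time intervals, and
by Boutros and Markfelder \cite{BM} for \eqref{E:ED} globally in time, under
assumption \eqref{E:GAMMA}. These density results modify the datum. Existence for
\emph{prescribed} data is the open problem that led Westdickenberg \cite{W} to
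select dissipative solutions that come as close as possible to being weak
solutions. For incompressible flow, Demmel and Wiedemann \cite{DW} recently
constructed, for every datum, weak solutions whose total energy never exceeds the
initial one. They leave the local inequality open. Our goal is to obtain the local
inequality \eqref{E:ED} for the compressible system and for all data.

\subsection*{Dissipative solutions}

Consider the linear system
\begin{equation}\label{E:LIN}
 \partial_t\rh+\dv m=0,\qquad\partial_tm+\dv\UU=0,
\end{equation}
with $\UU$ symmetric, and the relaxed energy density
\begin{equation}\label{E:H}
 H:=E(V)+\tfrac12\tr\big(\UU-F(V)\big)
 =\tfrac12\tr\UU+\big(1-\tfrac d2(\gamma-1)\big)U(\rh).
\end{equation}

\begin{definition}\label{D:DISS}
A \emph{dissipative solution} consists of a weakly continuous curve $V$ with
$V_0=\bar V$ and a weakly measurable family of symmetric matrix-valued measures
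$\UU_t$ that solve \eqref{E:LIN}, with $\UU_t\ge F(V_t)$ and
$\int_{\T^d}H_t\le\bar E$ for a.e.\ $t$. We define
\[
 T_*:=\inf\big\{t\ge0\colon \E[V_t]<\bar E\text{ for some dissipative solution}\big\}
 \in[0,\infty].
\]
\end{definition}

After $T_*$ there is spare energy, and convex integration can be used. Before
$T_*$ the dissipative solution is unique and is a weak solution; see
Lemma~\ref{L:UNIQUE}. For incompressible flow, the corresponding alternative
underlies \cite{DW}. For \eqref{E:ED}, the main difficulty is the interval
$[0,T_*)$. It may extend beyond the life span of a classical solution, and nothing
can be modified there. We must show that a solution with no known regularity,
whose density may vanish or be unbounded, conserves energy locally.

\subsection*{The energy flux}

The energy does not control $Q$, which is cubic in $u$. But $|Q|\le\gamma|u|E$, so
$Q$ is integrable on sets where the velocity is bounded.

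\begin{definition}\label{D:ENT}
A weak solution $V$ is an \emph{entropy solution} if there are locally bounded
measurable functions $M_k\colon[0,\infty)\to[0,\infty)$, with $M_k(t)\to\infty$
for a.e.\ $t$, such that for all non-negative $\chi\in C^1_c([0,\infty)\times\T^d)$
\begin{equation}\label{E:PV}
 \int E(\bar V)\chi_0\,dx+\lim_{k\to\infty}\iint\Big(E(V)\partial_t\chi
 +1_{\{|u|\le M_k(t)\}}\,Q(V)\cdot\nabla\chi\Big)dx\,dt\ge0 .
\end{equation}
\end{definition}

By dominated convergence, \eqref{E:PV} is the usual weak form of \eqref{E:ED}
whenever $Q(V)$ is integrable on the support of $\chi$.

\subsection*{Main results}

\begin{theorem}\label{T:MAIN}
Assume \eqref{E:GAMMA}. Every initial datum has a global entropy solution. More
precisely:
\begin{enumerate}[label=(\roman*)]
\item On $[0,T_*)$ it is the only dissipative solution, and \eqref{E:PV} is an
equality for all $\chi$ supported in $[0,T_*)\times\T^d$.
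\item If $T_*<\infty$, there are infinitely many entropy solutions that have
smooth positive density and locally bounded velocity in $(T_*,\infty)\times\T^d$.
There they satisfy $\partial_tE+\dv Q=e'(t)$ in distributions, for a smooth
function $e$. One can arrange either $e'\equiv0$ or $e'<0$.
\end{enumerate}
\end{theorem}

Without the principal value the theorem would be false.

\begin{theorem}\label{T:SHEAR}
For $f$ in a residual subset of $\bigcap_{p<3}L^p(\T)$, the only dissipative
solution with datum $\bar\rh=1$, $\bar u=f(x_2)e_1$ is the stationary one, and its
energy flux is not integrable on any non-empty open set.
\end{theorem}

On the other hand, a single shock removes the need for it. We call a planar
Riemann datum (two constant states separated by a hyperplane) \emph{active} if its
classical self-similar solution has no vacuum and contains a shock or a slip line.

\begin{theorem}\label{T:SHOCK}
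Assume \eqref{E:GAMMA}. Suppose that $\bar V$ coincides with an active Riemann
datum in some ball centered on the interface, and is arbitrary elsewhere. Then
$T_*=0$. Hence there are infinitely many weak solutions that are locally bounded
and satisfy \eqref{E:ED} in distributions on all of $(0,\infty)\times\T^d$.
\end{theorem}

For scale invariant data we obtain solutions that are bounded up to $t=0$.

\begin{theorem}\label{T:RIEMANN}
Let $\gamma>1$, and let $\bar V$ be constant on each of finitely many sectors of
$\R^2$ with vertex $0$. Suppose that the planar Riemann problems between adjacent
sectors are free of vacuum and that at least one of them is active. Then there are
infinitely many bounded solutions of \eqref{E:IEE} on $[0,\infty)\times\R^2$ with
datum $\bar V$ and density bounded away from zero that satisfy \eqref{E:ED} in the
usual weak form, including the initial term.
\end{theorem}

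\begin{remark}
The two-dimensional Riemann problem goes back to \cite{ZZ}. The existence results
known to us concern special configurations, such as interacting rarefactions
\cite{LZ}, or the potential flow model \cite{ChenFeldman}. We do not claim that the
solutions of Theorem~\ref{T:RIEMANN} are self-similar, and the theorem does not
address the wave patterns conjectured in \cite{ZZ}.
\end{remark}

\begin{remark}
These are existence results, and they do not select a physical solution. In
Theorems~\ref{T:MAIN} and~\ref{T:SHOCK} the velocity may be unbounded as
$t\downarrow T_*$. We do not know whether the principal value is ever needed for
smooth data, nor whether Theorem~\ref{T:MAIN} holds for $\gamma>1+2/d$ or on $\R^d$.
\end{remark}

\begin{remark}
The core of the paper is Section~\ref{S:DUAL}, which proves a converse of the
relative entropy method \cite{Dafermos}: if no dissipative solution loses energy,
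then there are Lipschitz test fields that certify this. They come from convex
duality, which was introduced for the Cauchy problem by Brenier \cite{Brenier} and
combined with time weights by Vorotnikov \cite{Vorotnikov}. Here the weight $a(t)$
comes from a Lagrange multiplier, and we have no upper bound for it. But the test
field approximates the solution with relative energy $O(\ep/a)$, and its one-sided
Lipschitz constant is $O(|a'|/a)$. The product of the two has a small time integral
whatever $a$ is. Vacuum and high densities require a further estimate, given in
Lemma~\ref{L:BERN}.
\end{remark}

\section{Convex Integration}

In this section $\gamma>1$ is arbitrary, and the spatial domain is $\T^d$ or
$\R^d$. The scheme is that of \cite{DLS1}. The idea of treating the energy flux as
an additional unknown is due to \cite{GK,Markfelder}, and a statement close to the
following one is in \cite{BM}. We include a proof of the version we need.

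\begin{proposition}\label{P:CI}
Let $(\rh,m,\UU,q)$ be continuous on a non-empty open space-time set $G$, with
values in a compact subset of $\{\rh>0,\ \UU>F(\rh,m),\ q\in\R^d\}$. There are
infinitely many $m'\in L^\infty(G)$ such that, with $V':=(\rh,m')$, the functions
\[
 (w,\Sigma,j):=\big(m'-m,\ F(V')-\UU,\ Q(V')-q\big),
\]
extended by zero, satisfy in all of space-time
\begin{equation}\label{E:PERT}
 \dv w=0,\qquad\partial_tw+\dv\Sigma=0,\qquad\partial_t\tfrac12\tr\Sigma+\dv j=0.
\end{equation}
\end{proposition}

Note that $E(V')=H+\frac12\tr\Sigma$. Thus passing from $(\rh,m,\UU,q)$ to $V'$
preserves both \eqref{E:LIN} and the distribution $\partial_tH+\dv q$.

\begin{proof}
\textbf{Step 1.} For $y\in G$ and $\rh=\rh(y)$ let
\[
 K_y:=\big\{\big(\rh u,F(\rh,\rh u),Q(\rh,\rh u)\big)\colon|u|\le N\big\},
\]
and let $O_y$ be the interior of its convex hull. The affine map
$(m,\UU,q)\mapsto(m,\UU-P\one,q-U'm)/\rh$ sends the points of $K_y$ to
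$k(u):=(u,u\otimes u,\frac12|u|^2u)$. An affine function that is non-negative on
$k(\R^d)$ has no cubic term, and its quadratic term is positive semidefinite. It is
therefore non-negative on the open set $\{(v,A,q)\colon A>v\otimes v\}$, which
consequently lies in the interior of the convex hull of $k(\R^d)$. By compactness
we can fix $N$ such that $\zeta_0(y):=(m,\UU,q)(y)\in O_y$ for all $y\in G$. Having
fixed $N$, we cut $G$ along a grid of hyperplanes and assume that it is bounded.

Write a point $\zeta\in O_y$ as a convex combination $\sum\lambda_i\zeta_i$ of a
bounded number of points of $K_y$, with $\lambda_1$ the largest coefficient. Let
$\bar\zeta$ be the longest of the vectors $\frac12\lambda_i(\zeta_i-\zeta_1)$. Then
\begin{equation}\label{E:SEG}
 \zeta+[-1,1]\bar\zeta\subset O_y,\qquad|\bar\zeta|\ge c\dist(\zeta,K_y)>0 .
\end{equation}

\step2 The difference of two points of $K_y$, with velocities $u_1\ne u_2$, has the
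form $(\bar w,\bar w\otimes b+b\otimes\bar w,\bar\jmath)$, where
$\bar w=\rh(u_1-u_2)$ and $b=(u_1+u_2)/2$. Choose a unit vector $\nn\perp\bar w$.
Since $u_1\cdot\nn=u_2\cdot\nn$, the vector $\bar k:=\bar\jmath-(\bar w\cdot b)b$
is also orthogonal to $\nn$. Let $D_b:=\partial_t+b\cdot\nabla$. For any vector $z$
the field $\mathcal P_zf:=z(\nn\cdot\nabla f)-\nn(z\cdot\nabla f)$ is
divergence-free. Hence
\begin{gather*}
 w=\Delta\mathcal P_{\bar w}f,\qquad
 \Sigma=w\otimes b+b\otimes w-\nabla D_b\mathcal P_{\bar w}f
 -(\nabla D_b\mathcal P_{\bar w}f)^{\mathrm T},\\
 j=(w\cdot b)b-\nabla(b\cdot D_b\mathcal P_{\bar w}f)+\Delta\mathcal P_{\bar k}f
\end{gather*}
solve \eqref{E:PERT} for every smooth $f$. Take
$f=\lambda^{-3}\chi\cos(\lambda\nn\cdot(x-tb))$ with a cut-off function $\chi$. Then
$(w,\Sigma,j)$ equals $\chi\sin(\lambda\nn\cdot(x-tb))$ times the given difference,
up to $O(1/\lambda)$.

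\step3 Let $\mathcal X_0$ be the set of $\zeta$ such that $\zeta(y)\in O_y$ on $G$
and $\zeta-\zeta_0\in C_c^\infty(G)$ solves \eqref{E:PERT}. Its weak closure
$\mathcal X$ in $L^2(G)$ is compact and metrizable. Let $\zeta\in\mathcal X_0$. By
continuity and Vitali's theorem there are finitely many disjoint closed balls,
carrying half of $\int_G\dist(\zeta,K_y)^2$, on each of which \eqref{E:SEG} holds
with a fixed $\bar\zeta$ and with $c/2$ in place of $c$. Adding the waves of Step~2
in these balls, we obtain $\zeta^\lambda\in\mathcal X_0$ for large $\lambda$, with
\[
 \zeta^\lambda\rightharpoonup\zeta,\qquad
 \liminf_{\lambda\to\infty}\|\zeta^\lambda-\zeta\|_{L^2}^2
 \ge c'\int_G\dist(\zeta,K_y)^2\,dy .
\]
The identity from $\mathcal X$ to $L^2$ with the strong topology is a pointwise limit
of mollifications, so its points of continuity are dense. Approximating such a point
$\zeta$ by elements of $\mathcal X_0$ and passing to a diagonal sequence above, we get
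$\zeta(y)\in K_y$ a.e. Thus the first component $m'$ of $\zeta$ has the required
property. It differs from $m$, because \eqref{E:PERT} implies $\int_G\tr\Sigma=0$,
whereas $\UU>F(\rh,m)$. Since $m$ is a weak limit of such $m'$, there are infinitely
many of them.
\end{proof}

\section{Dissipative Solutions}

\subsection{Uniqueness}

Breit, Feireisl and Hofmanov\'a \cite{BFH} prove that for every datum of finite
energy there is a global solution of \eqref{E:LIN} with $\UU=F(V)+R+\pi\one$, where
$R\ge0$ and $\pi\ge0$ are measures and
$\E[V_t]+\int(\frac12\tr R_t+\frac1{\gamma-1}\pi_t)\le\bar E$ for a.e.\ $t$. By
\eqref{E:GAMMA} this is a dissipative solution. In particular, a dissipative solution
can be \emph{restarted} at any time $s$, after which $\int H_t\le\E[V_s]$. This device
is also used in \cite{FJL,DW}. Since $F$ and $H$ are convex, finite and countable
convex combinations of dissipative solutions are dissipative solutions. By lower
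semicontinuity, $\E[V_t]\le\bar E$ for all $t$.

\begin{lemma}\label{L:UNIQUE}
All dissipative solutions have the same $V_t$ for $t\le T_*$, and $\UU_t=F(V_t)$ for
a.e.\ $t<T_*$. If $T_*<\infty$, there are a dissipative solution and a continuous
non-decreasing function $\eta$ on $[T_*,\infty)$, positive on $(T_*,\infty)$, such that
\[
 \eta(T_*)=\bar E-\E[V_{T_*}],\qquad\int H_t\le\bar E-\eta(t)
 \quad\text{for a.e.\ }t>T_* .
\]
\end{lemma}

\begin{proof}
For $t<T_*$, two solutions and their average all have energy $\bar E$. The first claim
follows from strict convexity and weak continuity, and the second from \eqref{E:H}. If
$\E[V_{T_*}]<\bar E$, we restart at $T_*$. Otherwise there are $t_n\downarrow T_*$ and
solutions $V^n$ with $\E[V^n_{t_n}]<\bar E$. We restart $V^n$ at $t_n$ and average with
weights $2^{-n}$. Then any continuous non-decreasing minorant of
$\sum_{t_n<t}2^{-n}(\bar E-\E[V^n_{t_n}])$ that is positive for $t>T_*$ can serve as
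$\eta$.
\end{proof}

\subsection{Random Galilean Transformations}\label{SS:GAL}

We will regularize both solutions and test functions in the following way. Let
$\nu\ge0$ be Lipschitz and non-decreasing, with $\nu(t)>0$ for $t>0$. With a standard
Brownian motion $B$ in $\R^d$, put $Y_t:=B_{\nu(t)}$ and $X_t:=\int_0^tY_s\,ds$. Then
$(X_t,Y_t)$ is a centered Gaussian vector, and $X_t$ has covariance $\sigma(t)^2\one$,
where
\begin{equation}\label{E:SIGMA}
 \sigma(t)^2=2\int_0^t(t-s)\nu(s)\,ds .
\end{equation}
Consider functions of $(t,x,\xi)$, with $\xi\in\R^d$, of the form
\begin{equation}\label{E:G}
 g=\phi(t,x)+\xi\cdot\psi(t,x)-\tfrac12a(t)|\xi|^2,\qquad
 \ell:=(\partial_t+\xi\cdot\nabla_x)g,
\end{equation}
with $\phi,\psi$ smooth and $a$ Lipschitz. The average
$\tilde g(t,x,\xi):=\EX\,g(t,x-X_t,\xi-Y_t)$ has the same form, with the same $a$ and
with $\tilde\psi=\EX\,\psi(t,x-X_t)$. It\^o's formula gives
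\begin{equation}\label{E:ITO}
 (\partial_t+\xi\cdot\nabla_x)\tilde g=\EX\,\ell(t,x-X_t,\xi-Y_t)-\tfrac d2a\nu' .
\end{equation}

\subsection{Strict Subsolutions}

A \emph{strict subsolution} is a smooth solution of \eqref{E:LIN} with $\rh>0$ and
$\UU>F(V)$.

\begin{proposition}\label{P:SUB}
Let $T_*<\infty$ and $V_*:=V_{T_*}$. Let $s_k\downarrow T_*$, and let $\mu\ge0$ be a
measure on $\T^d$ of mass $\bar E-\E[V_*]$. There is a strict subsolution on
$(T_*,\infty)\times\T^d$ with
\[
 V_t\rightharpoonup V_*\quad(t\downarrow T_*),\qquad
 H_{s_k}\overset*\rightharpoonup E(V_*)+\mu\quad(k\to\infty).
\]
Its total energy $e(t):=\int H_t$ tends to $\bar E$ as $t\downarrow T_*$, and one can
arrange either $e'\equiv0$ or $e'<0$.
\end{proposition}

\begin{proof}
We shift time so that $T_*=0$.

\step1 Take the solution of Lemma~\ref{L:UNIQUE} and a smooth $\nu$ as above, with
$\nu(0)=0$ and $d\nu\le\eta/2$. Define
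\[
 (\tilde\rh,\tilde m,\tilde\UU)_t:=\EX\,\big(\rh,\ m-\rh Y,\
 \UU-m\otimes Y-Y\otimes m+\rh Y\otimes Y\big)_t(\,\cdot+X_t).
\]
The weak form of \eqref{E:LIN} pairs $(\rh,m,\UU)$ with the coefficients of the
quadratic polynomial $\ell$ in \eqref{E:G}, for $a=0$. Therefore \eqref{E:ITO} shows
that the new triple solves \eqref{E:LIN}. A Galilean boost does not change $\UU-F(V)$,
so Jensen's inequality gives $\tilde\UU\ge F(\tilde V)$ and
$\int\tilde H_t\le\bar E-\eta+d\nu/2$. Moreover $\tilde V_t\rightharpoonup V_*$ as
$t\downarrow0$. Locally uniformly in $t>0$, all spatial derivatives of the triple are
bounded and $\tilde\rh$ is bounded away from zero. By \eqref{E:LIN}, $\tilde V$ and its
spatial derivatives are locally Lipschitz in time.

\step2 Let $\theta_i(t)$ be a locally finite smooth partition of unity on $(0,\infty)$
with compact supports. Let $(V^i,\UU^i)$ be a mollification of $(\tilde V,\tilde\UU)$ in
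time at scale $\delta_i$. The triple $\sum\theta_i(V^i,\UU^i)$ is smooth and satisfies
$\UU\ge F(V)$. It solves \eqref{E:LIN} up to the smooth residual
$(r_\rh,r_m)=\sum\theta_i'(V^i-\tilde V)$, which has spatial mean zero. We have
\[
 \partial_tr_\rh=\sum_i\big(\theta_i''(\rh^i-\tilde\rh)-\theta_i'\dv(m^i-\tilde m)\big).
\]
Hence $r_\rh$, $r_m$ and $\partial_tr_\rh$ are bounded by any prescribed positive
continuous function of $t$, if the $\delta_i$ are small. Let $\mathcal R$ be a right
inverse of the divergence, of order $-1$, with values in symmetric matrices. We subtract
$\nabla\Delta^{-1}r_\rh$ from the momentum, and we add
$\frac12\nu\one-\mathcal R(r_m-\nabla\Delta^{-1}\partial_tr_\rh)$ to the flux.

For small $\delta_i$ the result is a strict subsolution with $V_t\rightharpoonup V_*$ and
total energy $e_0\le\bar E-\eta+d\nu\le\bar E-\eta/2$. In particular
$\limsup_{t\downarrow0}e_0(t)\le\E[V_*]$. Since $H\ge E(V)$, lower semicontinuity implies
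$H_t\overset*\rightharpoonup E(V_*)$ as $t\downarrow0$.

\step3 Choose a smooth $e>\bar E-\eta/2$ with $e(0+)=\bar E$ and with $e'\equiv0$ or
$e'<0$. Add $c(t)\one$ to $\UU$, where $c:=\frac2d(e-e_0)>0$. The total energy becomes
$e$, and if $\mu=0$ we are done. Otherwise let $p_k$ be smooth probability densities
converging weakly* to $\mu/\mu(\T^d)$. Near $s_k$ we also add
\[
 c(s_k)\big(\vartheta_k\Delta p_k,\ -\vartheta_k'\nabla p_k,\ \vartheta_k''(p_k-1)\one\big),
\]
which solves \eqref{E:LIN}. Here $\vartheta_k(t)$ is supported within distance $\ep_k$ of
$s_k$, with $|\vartheta_k|+|\vartheta_k'|\le\ep_k$ and
$-\ep_k\le\vartheta_k''\le1=\vartheta_k''(s_k)$. For example, let $\vartheta_k''$ be a very
narrow bump minus a wider one with the same integral, both even about $s_k$.

For fixed $k$ and $\ep_k\to0$ we have $c(t)+c(s_k)\vartheta_k''(p_k-1)\ge-o(1)$, and $V$
changes by $o(1)$. So strictness persists. The total energy changes by $o(1)$, which we
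undo by adjusting $c$. At time $s_k$ the energy density is that of Step~2 plus
$\frac d2c(s_k)p_k+o(1)$. Since $\frac d2c(s_k)\to\mu(\T^d)$, the claim follows.
\end{proof}

\section{Local Conservation of Energy}\label{S:DUAL}

In this section we fix $0<T<T'<T_*$, and $V$ denotes the unique solution on $[0,T']$.
Constants may depend on $d,\gamma,\kappa,\bar E,T,T'$, but not on the small parameter
$\ep$. Let $\gamma'=\gamma/(\gamma-1)$. By \eqref{E:GAMMA} we have
\[
 \beta:=\frac12\Big(\frac1\gamma+\frac d{\gamma'}\Big)<1,
\]
and we fix $\delta>0$ such that $\beta(1+\delta)<1$.

\subsection{Dual Fields}

A \emph{dual field} consists of Lipschitz functions $a(t)>0$ and $Z=(\phi,\psi)$ such that,
for a.e.\ $t$,
\begin{equation}\label{E:OSL}
 a'<0,\qquad\xi\cdot\nabla\psi\,\xi\ge-\tfrac12|a'||\xi|^2\quad\text{for all }\xi\in\R^d .
\end{equation}
With $g,\ell$ as in \eqref{E:G} and $b:=|a'|/(\gamma-1)+\dv\psi\ge0$, we define, for an
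arbitrary state $W=(\rh,m)$,
\begin{align*}
 L(W)&:=|a'|E(W)+\rh\,\partial_t\phi+m\cdot(\nabla\phi+\partial_t\psi)+F(W):\nabla\psi\\
 &\phantom{:}=\rh\,\ell(t,x,u)+bP(\rh),
\end{align*}
and $L_*(t,x):=\inf_WL(W)\le0$. We think of $Z/a$ as the entropy variables of a state
$\hat V=(\hat\rh,\hat\rh v)$, given by
\[
 v:=\psi/a,\qquad h:=\phi/a+\tfrac12|v|^2,\qquad U'(\hat\rh)=h_+ .
\]
Note that $g=a(h-\frac12|\xi-v|^2)$. With $\hat P:=P(\hat\rh)$, the relative energy and its
flux are
\begin{align}
 E_Z(W)&:=E(W)-W\cdot Z/a+\hat P=\tfrac12\rh|u-v|^2+U(\rh)-h\rh+\hat P,\notag\\
 Q_Z(W)&:=Q(W)-(m\phi+F(W)\psi)/a+\hat Pv\notag\\
 &\phantom{:}=E_Z(W)u+(P(\rh)-\hat P)(u-v).\label{E:QZ}
\end{align}
By homogeneity and strict convexity of $U$, we have
\begin{equation}\label{E:COER}
 E_Z(W)\ge\tfrac12\rh|u-v|^2+c(\rh^{\gamma/2}-\hat\rh^{\gamma/2})^2+\rh h_- .
\end{equation}
If $W$ solves \eqref{E:IEE} in an open set, then there
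\begin{align}
 \partial_t(W\cdot Z)+\dv(m\phi+F(W)\psi)&=L(W)+a'E(W),\label{E:IDA}\\
 \partial_t(a\hat P)+\dv(\hat P\psi)&=L(\hat V).\label{E:IDB}
\end{align}
The first identity is the product rule. The second is the chain rule, since $\hat P$ is a
$C^1$-function of $Z/a$ with gradient $\hat V$.

\begin{proposition}\label{P:DUAL}
For all small $\ep>0$ there is a dual field on $[0,T]$, with $a\ge T'-T$, such that
\begin{gather}
 \sup_t\,a\int E_Z(V_t)\,dx+\int_0^T\!\!\int\big(L(V)-L_*\big)+\big(L(\hat V)-L_*\big)\,dx\,dt
 \le C\ep,\label{E:ACC}\\
 \int\rh|\phi|\,dx+\int_t^T\!\!\int|L(V)|\,dx\,ds\le Ca(t),\qquad
 \|\psi_t\|_\infty\le C(a+|a'|),\label{E:BND}\\
 \phi\le Ca\,\sigma^{-2\beta},\qquad\ell(t,x,\xi)\ge-n(t)\,\sigma(t)^{-2\beta}.\label{E:PTW}
\end{gather}
The bounds on $\psi$ and $\ell$ hold for a.e.\ $t$ and all $x,\xi$. The function $n\ge0$
satisfies $\int_t^Tn\,ds\le Ca(t)$, and $\sigma$ is given by \eqref{E:SIGMA} with
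$\nu=\ep(1+a)^{-1-\delta}$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Let $\mathcal K$ be the set of all $(W,\UU)$ on $(0,T')\times\T^d$ with
$\UU_t\ge F(W_t)$ and $\int H_t\le\bar E$ for a.e.\ $t$. No equation is imposed. This set
is convex and weak* compact. For smooth $Z$ with $Z_{T'}=0$, let
\[
 \Phi_t(W,\UU):=\E[W]+\int\big(\rh\,\partial_t\phi+m\cdot(\nabla\phi+\partial_t\psi)\big)dx
 +\int\nabla\psi:\UU(dx).
\]
The functional $\int_0^{T'}\Phi_t\,dt+\int\bar V\cdot Z_0\,dx$ is convex and lower
semicontinuous on $\mathcal K$, and affine in $Z$. Its supremum over $Z$ is infinite unless
$(W,\UU)$ is a dissipative solution on $[0,T']$. Such a solution extends to all times by
restarting, so in that case the supremum is $T'\bar E$. By the minimax theorem \cite{Fan},
there is a $Z$ for which the functional is at least $T'\bar E-\ep$ on all of $\mathcal K$.

Let $k(t,s)$ be the infimum of $\Phi_t$ over time-independent pairs with $\UU\ge F(W)$ and
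$\int H\le s$. It is continuous in $t$, convex and non-increasing in $s\ge0$, and
$k(t,0)=0$. Using elements of $\mathcal K$ that are piecewise constant in time, we get
\[
 \int_0^{T'}k(t,\bar E)\,dt+\int\bar V\cdot Z_0\,dx\ge T'\bar E-\ep .
\]
The function $\lambda(t):=-\partial_s^+k(t,\bar E)\ge0$ is bounded and measurable, and
\begin{equation}\label{E:MULT}
 \Phi_t(W,\UU)+\lambda\int H\ge k(t,\bar E)+\lambda\bar E\qquad\text{whenever }\UU\ge F(W).
\end{equation}
Put $a(t):=\int_t^{T'}(1+\lambda)\,ds$. Adding large multiples of $\xi\otimes\xi\,\delta_x$ to
$\UU$ in \eqref{E:MULT} shows that $\xi\cdot\nabla\psi\,\xi\ge-\lambda|\xi|^2/2$. Hence
$(a,Z)$ is a dual field on $[0,T')$, and $L_*$ is bounded. Taking $\UU=F(W)$ and minimizing
over simple functions $W$ gives $\int L_*\,dx\ge k(t,\bar E)+\lambda\bar E$. On the other
hand, \eqref{E:IDA} and $\E[V_t]=\bar E$ imply
\begin{equation}\label{E:LV}
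 \int_0^{T'}\!\!\int L(V)\,dx\,dt=a(0)\bar E-\int\bar V\cdot Z_0\,dx .
\end{equation}
Since $a(0)=T'+\int\lambda\,dt$, we conclude that
\begin{equation}\label{E:GAP}
 \int_0^{T'}\!\!\int\big(L(V)-L_*\big)\,dx\,dt\le C\ep .
\end{equation}

\step2 We show that \eqref{E:ACC} and \eqref{E:BND} hold for every dual field with this $a$
that satisfies \eqref{E:GAP} and has $Z/a$ bounded. The field of Step~1 is one, since
$a\ge T'-t$. By \eqref{E:IDA} and \eqref{E:IDB}, the function $y:=a\int E_Z(V_t)\,dx$
satisfies $y'=\int(L(\hat V)-L(V))\,dx$, and $y(T'-)=0$. Therefore
\[
 y(t)+\int_t^{T'}\!\!\int\big(L(\hat V)-L_*\big)=\int_t^{T'}\!\!\int\big(L(V)-L_*\big)\le C\ep,
\]
which gives \eqref{E:ACC}. For $t\le T$ we deduce from \eqref{E:COER} and H\"older's inequality
that
\begin{equation}\label{E:PP}
 \int\big(\hat P+\rh|v|^2+\rh|h|\big)dx\le C,\qquad\int|P(\rh)-\hat P|\,dx\le C\sqrt{\ep/a}.
\end{equation}
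Thus $\int(\rh|\phi|+|m||\psi|)\,dx\le Ca$. Integrating \eqref{E:IDA}, we find
$|\int_t^T\!\int L(V)|\le Ca(t)$. Since $L_*\le0$, estimate \eqref{E:GAP} then gives
\begin{equation}\label{E:LSTAR}
 \int_t^T\!\!\int\big(|L_*|+|L(V)|\big)\le Ca(t).
\end{equation}
By \eqref{E:OSL} and periodicity,
\[
 \big(\psi(x)-\psi(x')\big)\cdot(x-x'+z)\ge-\tfrac12|a'||x-x'+z|^2
 \quad\text{for }x,x'\in[0,1)^d,\ z\in\mathbb Z^d .
\]
The choices $z=\pm(d+1)e_i$ show that the oscillation of $\psi_t$ is at most $C|a'|$. Together
with $\int\rh|\psi|\,dx\le Ca$ this proves \eqref{E:BND}.

\step3 We apply Section~\ref{SS:GAL} with $\nu=\ep(1+a)^{-1-\delta}$ and add
$c(t):=-\frac d2\int_t^{T'}a\nu'\,ds$ to $\tilde g$. Note that $|c|\le C\ep\min\{1,a\}$. We obtain
a dual field $(a,\tilde Z)$ with $\tilde Z/a$ bounded. By \eqref{E:ITO},
\[
 \tilde\ell=\EX\,\ell(t,x-X_t,\xi-Y_t),\quad\tilde b=\EX\,b(t,x-X_t),\quad\text{hence}\quad
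 \tilde L_*\ge\EX\,L_*(t,x-X_t).
\]
So the integral of $L_*$ has not decreased. At time zero, $\tilde\psi=\psi$ and
$\tilde\phi-\phi=c(0)-\frac d2a(0)\nu(0)=O(\ep)$. By \eqref{E:LV} the new field satisfies
\eqref{E:GAP}, and by Step~2 it satisfies \eqref{E:ACC} and \eqref{E:BND}.

It remains to prove \eqref{E:PTW} for the new field. For small $\ep$ we have $\sigma\le1$, and we
use the standard bounds for convolution with a Gaussian of width $\sigma$. Since $g\le ah_+$,
$c\le0$, and $\|h_+\|_{L^{\gamma'}}\le C$ by \eqref{E:PP}, we have
$\tilde\phi\le Ca\sigma^{-d/\gamma'}\le Ca\sigma^{-2\beta}$. The oscillation bound gives
$\tilde b\le C|a'|/\sigma$, and we also have $|\tilde L_*|\le C\sigma^{-d}\int|L_*|\,dx$. Optimizing
the inequality $r\tilde\ell+\tilde bP(r)\ge\tilde L_*$ over $r>0$, we find
\[
 \tilde\ell\ge-C\tilde b^{1/\gamma}|\tilde L_*|^{1/\gamma'}\ge-n\sigma^{-2\beta},\qquad
 n:=C\Big(|a'|+\int|L_*|\,dx\Big).
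\]
The bound on $n$ follows from \eqref{E:LSTAR}.
\end{proof}

\subsection{The Bernoulli Term}

From now on $(a,Z)$ is the field of Proposition~\ref{P:DUAL}. The critical part of the flux in
\eqref{E:IDA} is $m\phi$. Near vacuum $\phi$ can be very negative, and $u$ can be very large at the
same place. The energy bound only controls $\phi$ in $L^1(\rh)$, while we need it in $L^2(\rh)$.

\begin{lemma}\label{L:BERN}
Let $J=(t_0,t_1)\subset(0,T)$ be an interval on which $\alpha\le a\le2\alpha$, where
$\alpha\ge T'-T$. Then
\[
 \int_J\|\phi_t/\alpha\|_{L^2(\rh_t)}\,dt\le C\Theta,\qquad\Theta:=(\alpha^{1+\delta}/\ep)^{\beta/2}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} For small $\ep$ we have $\Theta\ge1$. The weight
\[
 \omega(t):=\Theta(t-t_0)^{-\beta}+\frac1\alpha\Big(|a'|+\|\psi_t\|_\infty+\int|L(V)|\,dx\Big)
\]
satisfies $\omega\ge c$ and $\int_J\omega\le C\Theta$, by \eqref{E:BND}. From \eqref{E:SIGMA} we get
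$\sigma^{-\beta}\le C\Theta(t-t_0)^{-\beta}$ on $J$. Hence \eqref{E:BND} and \eqref{E:PTW} imply, for
$s\in J$,
\begin{equation}\label{E:LOSS}
 \|(\phi_s)_+\|_{L^2(\rh_s)}\le C\alpha\,\omega(s),\qquad
 \int_s^{t_1}\sup_{x,\xi}\ell_-\,dt\le C\alpha\,\omega(s)^2 .
\end{equation}
So it suffices to consider $D:=\phi_-/\alpha$, which satisfies $\int\rh D\,dx\le C$. Put
$N(t):=\|D_t\|_{L^2(\rh_t)}$ and $I:=\int_JN\,dt$. We know that $I$ is finite, since $\phi$ is bounded.

For $i\ge0$ let $\tau_i:=4^{-i}|J|$. Choose $s_i\in t_0+(\tau_i/2,\tau_i)$ such that $\omega(s_i)$ does
not exceed the mean of $\omega$ over this interval, and set $s_{-1}:=t_1$. Let $\omega_i$ be the integral
of $\omega$ over $J\cap(t_0+(\tau_i/2,16\tau_i))$. Then
\[
 \sum_i\omega_i\le C\Theta,\qquad c\le\omega(s_j)\le C\omega_i/\tau_i
 \quad\text{for }j\in\{i,i-1,i-2\},\ j\ge0 .
\]

\step2 We show that $D$ has a Lipschitz majorant after time $s_{i-1}$. Let $i\ge1$ and $x,x'\in\T^d$.
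Join $(s_i,x')$ to $(s_{i-1},x)$ by a segment with velocity $\xi$, where
$|\xi|\le\dist(x,x')/\tau_i\le C/\tau_i$. Along it, the derivative of $g(\cdot,\cdot,\xi)$ is $\ell$. By
\eqref{E:LOSS},
\begin{multline*}
 \phi(s_{i-1},x)\ge\phi(s_i,x')-|\xi|\big(\|\psi_{s_i}\|_\infty+\|\psi_{s_{i-1}}\|_\infty\big)\\
 -\tfrac12\big(a(s_i)-a(s_{i-1})\big)|\xi|^2-C\alpha\,\omega(s_i)^2 .
\end{multline*}
Since $a(s_i)-a(s_{i-1})\le\alpha\omega_i$, the terms containing $\xi$ are bounded by
$\alpha B_i\dist(x,x')$, with $B_i:=C\omega_i/\tau_i^2$. Continuing from $(s_{i-1},x)$ with velocity zero,
we obtain for all $t\in[s_{i-1},t_1]$
\[
 D_t\le f_i+C\omega(s_i)^2,\qquad f_i(x):=\inf_{x'}\big(D(s_i,x')+B_i\dist(x,x')\big).
\]
The function $f_i$ is $B_i$-Lipschitz and $0\le f_i\le D_{s_i}$. Moreover $f_i\le CB_i$, because
$\min D_{s_i}\le C$ and $B_i\ge c$. Let $A_i:=\|f_i\|_{L^2(\rh_{s_i})}$. The continuity equation gives
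\begin{equation}\label{E:MOVE}
 \|f_i\|_{L^2(\rh_t)}\le A_i+(2\bar E)^{1/2}B_i|t-s_i|\le A_i+C\omega_i/\tau_i
 \quad\text{for }t\in[s_i,s_{i-2}].
\end{equation}
The function $(D_t-f_i)_+$ is bounded by $C\omega(s_i)^2$, and it is bounded in $L^1(\rh_t)$. Therefore
\begin{equation}\label{E:NI}
 N(t)\le A_i+C\omega_i/\tau_i\qquad\text{for }t\in[s_{i-1},s_{i-2}].
\end{equation}

\step3 We estimate $A_i$ by $A_{i-1}$, that is, by a quantity at a \emph{later} time. Let $i\ge2$ and
$I_i:=\int_{s_i}^{s_{i-2}}N\,dt$. We test \eqref{E:IDA} with $f_i/\alpha$ on $(s_i,s_{i-2})$. The boundary
terms containing $\rh\phi_+$ and $m\cdot\psi$ are estimated by the Cauchy--Schwarz inequality and
\eqref{E:LOSS}. The flux satisfies $\int|m\phi+F\psi|\,dx\le C\alpha(N+\omega)$, and the right-hand side of
\eqref{E:IDA} has $L^1$-norm at most $C\alpha\omega$. Using \eqref{E:MOVE}, we find
\[
 A_i^2\le\int f_i\rh_{s_i}D_{s_i}\,dx
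 \le\Big(A_i+\frac{C\omega_i}{\tau_i}\Big)\Big(N(s_{i-2})+\frac{C\omega_i}{\tau_i}\Big)+CB_i(\omega_i+I_i).
\]
By \eqref{E:NI}, $N(s_{i-2})\le A_{i-1}+C\omega_{i-1}/\tau_{i-1}$. For non-negative numbers,
$x^2\le(x+p)q+r$ implies $x\le p+q+\sqrt r$. Hence
\[
 \tau_iA_i\le\tfrac14\tau_{i-1}A_{i-1}+C\big(\omega_i+\omega_{i-1}+\sqrt{\omega_iI_i}\big).
\]
For $i=1$ we have $A_1^2\le CB_1$, so that $\tau_1A_1\le C\sqrt{\omega_1}\le C\Theta$. We sum over $i$, using
$\sum I_i\le2I$ and \eqref{E:NI}, to get
\[
 I\le C\sum_{i\ge1}(\tau_iA_i+\omega_i)\le C\Theta+C\sqrt{\Theta I}.
\]
Since $I$ is finite, it follows that $I\le C\Theta$.
\end{proof}

\subsection{The Energy Identity}

\begin{proposition}\label{P:LOCAL}
For all $T<T_*$ and $k\in\mathbb N$ there is a continuous function $M\ge k$ on $[0,T]$ such that, for all
$\chi\in C^1([0,T]\times\T^d)$,
\[
 \bigg|\Big[\int E(V_t)\chi_t\,dx\Big]_0^T-\int_0^T\!\!\int\Big(E\,\partial_t\chi
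 +1_{\{|u|\le M\}}Q\cdot\nabla\chi\Big)dx\,dt\bigg|\le\frac1k\|\chi\|_{C^1}.
\]
\end{proposition}

\begin{proof}
The field $Q-Q_Z=(m\phi+F\psi)/a-\hat Pv$ is integrable. By \eqref{E:IDA} and \eqref{E:IDB},
\[
 \partial_t(E-E_Z)+\dv(Q-Q_Z)=\big(L(V)-L(\hat V)+a'E_Z\big)/a .
\]
By \eqref{E:ACC}, the right-hand side has $L^1$-norm at most $C\ep+C\ep\int_0^T|a'|a^{-2}\,dt\le C\ep$, and
$\int E_Z\,dx\le C\ep$ for every $t$. Put $M(t):=2\|v_t\|_\infty+\ep^{-1/4}$. It remains to show that
\[
 \mathcal Q:=1_{\{|u|\le M\}}Q-(Q-Q_Z)\longrightarrow0\quad\text{in $L^1$ as }\ep\to0 .
\]
Where $|u|\le M$, formula \eqref{E:QZ} gives $|\mathcal Q|\le ME_Z+2M|P-\hat P|$. Where $|u|>M$, we have
$|u|\le2|u-v|$, and so
\[
 |\mathcal Q|\le2\rh|u-v||\phi|/a+2M\rh|u-v|^2+M|P-\hat P| .
\]
From \eqref{E:ACC} and \eqref{E:PP} we obtain
\[
 \int|\mathcal Q|\,dx\le C\sqrt{\ep/a}\,\big(M+\|\phi_t/a\|_{L^2(\rh_t)}\big).
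\]
Split $(0,T)$ into the intervals $J$ on which $\alpha\le a<2\alpha$, with $\alpha=2^j(T'-T)$ and $j\ge0$. By
\eqref{E:BND} we have $\int_JM\,dt\le C\ep^{-1/4}$. Lemma~\ref{L:BERN} now yields
\[
 \iint|\mathcal Q|\le C\sum_\alpha\Big(\ep^{1/4}\alpha^{-1/2}+\ep^{(1-\beta)/2}\alpha^{-(1-\beta(1+\delta))/2}\Big)
 \le C\big(\ep^{1/4}+\ep^{(1-\beta)/2}\big).\qedhere
\]
\end{proof}

\subsection{Comparison with Local Solutions}

\begin{proposition}\label{P:SPEED}
Let $W$ be a bounded solution of \eqref{E:IEE} on $[0,\tau)\times B_r(0)$, with density bounded away from zero
and datum $\bar V|_{B_r(0)}$. Suppose that it satisfies \eqref{E:ED} in the usual weak form, including the
initial term, and put $\D:=-\partial_tE(W)-\dv Q(W)\ge0$. If $T_*>0$, then $\D=0$ on $(0,\tau')\times B_{r/4}(0)$
for some $\tau'>0$.
\end{proposition}

\begin{proof}
In this proof $\rh,u$ refer to $W$, and constants may depend on $W$ and $r$. By \eqref{E:IDA} and \eqref{E:IDB},
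\begin{equation}\label{E:REL}
 \partial_t\big(aE_Z(W)\big)+a\dv Q_Z(W)+a\D=L(\hat V)-L(W)\le L(\hat V)-L_* .
\end{equation}
Let $C_0$ be the constant in \eqref{E:ACC}. With $C_1$ to be chosen, define
\[
 s:=(\ep/a)^{1/2d},\quad R(t):=\frac r2-C_1\int_0^t\Big(1+s\frac{|a'|}a\Big),\quad
 y(t):=a\int_{B_{R(t)}}E_Z(W_t)\,dx .
\]
Since $\int_0^Ts|a'|/a\le C\ep^{1/2d}$, we have $R\ge r/4$ on an interval $[0,\tau']$ that does not depend on the
small parameter $\ep$. Moreover $y(0+)\le C_0\ep$.

Consider a time at which $y\le3C_0\ep$. By \eqref{E:COER}, we have $|v|\le\|u\|_\infty+1$ in $B_R$, outside a set of
measure at most $C\ep/a\ll s^d$. Let $x\in B_R$ be close to the boundary and $\nn:=x/|x|$. Choose an orthonormal
basis with $\nn=d^{-1/2}\sum e_j$. For a small dimensional constant $c$, there are points $x_j\in B_R$ within distance
$cs$ of $x-se_j$ such that $|v(x_j)|\le C$. Then $\nn$ is a combination of the vectors $(x-x_j)/s$ with bounded
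non-negative coefficients. By \eqref{E:OSL}, $v(x)\cdot(x-x_j)\ge-Cs-Cs^2|a'|/a$. Hence
\[
 v(x)\cdot\nn\ge-C(1+s|a'|/a).
\]
Where $\hat\rh\le2\|\rh\|_\infty$, we have $|P-\hat P||u-v|\le CE_Z(W)$. Elsewhere $0\le\hat P-P\le CE_Z(W)$. In both
cases \eqref{E:QZ} gives
\[
 Q_Z(W)\cdot\nn\ge-C(1+s|a'|/a)E_Z(W),
\]
and we take this constant as $C_1$.

We test \eqref{E:REL} with $\min\{1,j(R(t)-|x|)_+\}$ and let $j\to\infty$. The boundary term is non-positive when
$y\le3C_0\ep$, and it is bounded for fixed $\ep$ at all other times. So $y$ has no upward jumps, and as long as
$y\le3C_0\ep$ we have
\[
 y(t)+\int_{(0,t)\times B_{r/4}}a\,d\D\le2C_0\ep .
\]
This estimate therefore holds up to $\tau'$. Since $a\ge T'-T$, the claim follows as $\ep\to0$.
\end{proof}

\section{Entropy Solutions}

\subsection{Global Existence}

\begin{proof}[Proof of Theorem~\ref{T:MAIN}]
If $T_*=\infty$, we use Lemma~\ref{L:UNIQUE} and Proposition~\ref{P:LOCAL} with $T=k$, and set $M_k:=k$ after time $k$.
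So let $T_*<\infty$. Choose $t_k\uparrow T_*$ (or $t_k=0$ if $T_*=0$) such that
$E(V_{t_k})\overset*\rightharpoonup E(V_*)+\mu$, where $V_*:=V_{T_*}$. By lower semicontinuity $\mu\ge0$, and its mass is
$\bar E-\E[V_*]$. Take $s_k\downarrow T_*$ and the subsolution of Proposition~\ref{P:SUB}. The smooth field
$q:=\nabla\Delta^{-1}(e'-\partial_tH)$ satisfies
\[
 \partial_tH+\dv q=e'(t).
\]
Partition $(T_*,\infty)$ into compact intervals in a locally finite way, with all $s_k$ among the endpoints. Apply
Proposition~\ref{P:CI} on each of the corresponding open slabs. This gives infinitely many solutions $V$ of \eqref{E:IEE} on
$(T_*,\infty)\times\T^d$ with the properties listed in (ii).

By \eqref{E:PERT} we have $\int\tr\Sigma\,dx=0$, so $\E[V_t]=e(t)\le\bar E$ for a.e.\ $t$. The weakly continuous
representative therefore satisfies $\E[V_t]\le\bar E$ for all $t$, and it is uniformly Lipschitz in time with values in the
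dual of $C^1$. It agrees with the subsolution at the times $s_k$, hence $V_t\rightharpoonup V_*$ as $t\downarrow T_*$. Joined
to the unique solution on $[0,T_*]$, it is a global weak solution.

On $[0,t_k]$ let $M_k$ be the function of Proposition~\ref{P:LOCAL}. Put $M_k:=0$ on $(t_k,s_k)$, and let $M_k\ge k$ be a
locally bounded majorant of $|u|$ on $[s_k,\infty)$. The $k$th term on the left-hand side of \eqref{E:PV} equals
\[
 \int E(V_{t_k})\chi_{t_k}\,dx-\int H_{s_k}\chi_{s_k}\,dx-\int_{s_k}^\infty\!\!\int e'\chi\,dx\,dt+O\big(1/k+s_k-t_k\big).
\]
The first two terms cancel in the limit. What remains is $-\int_{T_*}^\infty\!\int e'\chi\,dx\,dt\ge0$.
\end{proof}

\subsection{Shear Flows}

The combination of weak-strong stability with Baire's theorem in the next proof follows Galeati \cite{Galeati}.

\begin{proof}[Proof of Theorem~\ref{T:SHEAR}]
For $g\in C^\infty(\T)$ put $v:=g(x_2)e_1$ and $Z:=(U'(1)-\frac12|v|^2,v)$, and define $E_Z$ as before with $a=1$, so that
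$\hat\rh=1$. Consider a dissipative solution, and let $R:=\UU-F(V)$ and
\[
 y(t):=\bar E-\int V_t\cdot Z\,dx+P(1)=\int E_Z(V_t)\,dx+\bar E-\E[V_t].
\]
By \eqref{E:LIN} we have
\[
 y'=-\int g'\big(\rh(u_1-g)u_2+R_{12}\big)\le\|g'\|_\infty\,y,\quad\text{so}\quad
 y(t)\le\tfrac12\|f-g\|_{L^2}^2e^{t\|g'\|_\infty}.
\]
In the Fr\'echet space $\bigcap_{p<3}L^p(\T)$, the set of $f$ such that $\|f-g\|_{L^2}e^{k\|g'\|_\infty}<1/k$ for some smooth $g$
is open and dense. If $f$ belongs to these sets for all $k$, then \eqref{E:COER} gives $V_t=\bar V$ for all $t$. For every
rational interval $J$ and $k\in\mathbb N$, the set $\{\int_J|f|^3\le k\}$ is closed. It has empty interior, since one can add a
small multiple of $|x-x_0|^{-1/3}$ with $x_0\in J$. We conclude by Baire's theorem and $|Q(\bar V)|\ge\frac12|f|^3$.
\end{proof}

\subsection{Riemann Problems}

Here $\gamma>1$ is arbitrary unless stated otherwise. A \emph{fan} is a bounded function $(\rh,m,\UU,q)$ of $\xi=x/t$,
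continuous off a closed null set, with the following properties. It solves \eqref{E:LIN}, its \emph{dissipation}
$-\partial_tH-\dv q$ is non-negative, and for some $c>0$ we have $\rh\ge c$ and at every point of continuity
\[
 \text{either}\quad(\UU,q)=(F(V),Q(V))\qquad\text{or}\quad\UU\ge F(V)+c\one .
\]
Applied on the second set, Proposition~\ref{P:CI} turns a fan into bounded solutions of \eqref{E:IEE} with the same dissipation.

To create strictness we use the $C^{1,1}$-function $f_R:=(R^2t^2-|x|^2)_+^2/(Rt)^2$, in one or two space variables, and
\[
 S_R:=\big(\Delta f_R,\ -\nabla\partial_tf_R,\ \partial_t^2f_R\,\one\big).
\]
This is a self-similar solution of \eqref{E:LIN} supported in $\{|\xi|\le R\}$. There its density is $O(1)$, its momentum is
$O(R)$, and $\partial_t^2f_R\ge2R^2$. Suppose that $V$ is bounded and $\rh\ge c$. If $R$ is large and $\ep R$ is small, depending
only on these bounds, then
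\begin{equation}\label{E:STRICT}
 \text{adding $\ep S_R$ increases $\UU-F(V)$ by at least $\ep R^2\one$ on }\{|\xi|<R\}.
\end{equation}
We also note that for a bounded function $z(\xi)$ of $n$ variables,
\begin{equation}\label{E:SS}
 \partial_tz+\dv(\xi z)=nz/t .
\end{equation}

\begin{lemma}\label{L:FAN}
For every active Riemann datum there is a planar fan with non-zero dissipation that equals the datum for large $|\xi|$. As a
measure in the normal variable $\xi\in\R$, the dissipation is a bounded function plus finitely many atoms.
\end{lemma}

\begin{proof}
If the classical solution $W$ contains a shock, it is itself such a fan. Otherwise we open the slip line into a mixing zone, as
in \cite{Sz,KS,Horimoto}. Let $\nn$ be the normal. In a suitable Galilean frame, $W$ has density $\rh_0$ and velocity
$\pm we_1\perp\nn$ for small $\pm\xi>0$, with $w\ne0$. For small $s>0$, we replace it on $\{|\xi|<s\}$ by
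\[
 \rh=\rh_0,\quad m=0,\quad\UU=P(\rh_0)\one+\tfrac12\rh_0w^2e_1\otimes e_1-\rh_0sw(e_1\otimes\nn+\nn\otimes e_1).
\]
The jump conditions for \eqref{E:LIN} hold, and $\UU-F(V)\ge-2\rh_0s^2\one$. We add $\ep S_R$, with $R$ large and fixed and
$\ep R^2=3\rh_0s^2$. By \eqref{E:STRICT} the result is uniformly strict on $\{|\xi|<R\}$. The function $z:=H-E(W)$ satisfies
\[
 \int z\,d\xi=-\tfrac12\rh_0w^2s+O(s^2)<0
\]
for small $s$. This integral is the same in the original frame, to which we now return, because the changes of $\rh$ and $m$ have
integral zero. Let $\bar z<0$ be the mean of $z$ over the interval of strictness. Let $q_1'=\bar z-z$ on this interval, with $q_1$
continuous and zero outside, and put $q:=Q(W)+(\xi z+q_1)\nn$. By \eqref{E:SS} the dissipation equals $|\bar z|/t$ on the interval.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:SHOCK}]
Lemma~\ref{L:FAN} and Proposition~\ref{P:CI} provide a solution $W$ as in Proposition~\ref{P:SPEED} whose dissipation does not
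vanish on any set $(0,\tau')\times B_{r/4}$. Hence $T_*=0$, and Theorem~\ref{T:MAIN}(ii) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:RIEMANN}]
We fill the interaction region without regard to the energy, at a fixed cost. The cost is then paid by the dissipation along a
long piece of an active wave.

\step1 Along one active interface we use the fan of Lemma~\ref{L:FAN}, and along the others the classical planar solutions. For
large $R_0$ they combine into a fan $(A^0,q^0)$ on $\{|\xi|>R_0\}$, where $A^0=(\rh^0,m^0,\UU^0)$. Its dissipation is
$t^{-1}\mu(x/t)$. The measure $\mu$ is the sum of a bounded function and of finitely many uniform measures on half-lines, and
$\mu(\{2R_0<|\xi|<R\})\ge cR-C$.

Let $\theta(\xi)\in[0,1]$ be smooth, equal to zero near $\{|\xi|\le R_0\}$ and to one on $\{|\xi|\ge2R_0\}$. The triple
$\theta A^0+(1-\theta)(1,0,0)$ solves \eqref{E:LIN} up to a residual $r(t,x)\in\R^3$. This residual is homogeneous of degree $-1$,
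bounded by $C/t$, and supported in $\{|x|\le2R_0t\}$. We remove it by integration along rays in a cone; compare \cite{MT}. For
$N\ge2R_0$ choose $k\in C_c^\infty(B_N;\R^3)$ with $\int(1,p)\otimes k(p)\,dp=\one$ and $|k|\le CN^{-2}$. Let
\[
 f(t,x,p):=-\int_0^tk(p)\cdot r\big(s,x-(t-s)p\big)\,ds,
\]
so that $(\partial_t+p\cdot\nabla_x)f=-k\cdot r$. Then
\[
 \int|f|\,dp\le C\int_0^t\min\Big\{1,\frac{s^2}{N^2(t-s)^2}\Big\}\frac{ds}s\le\frac CN .
\]
The moments $\int(1,p,p\otimes p)f\,dp$ are bounded continuous functions of $\xi$, supported in $\{|\xi|\le N\}$, and adding them
cancels the residual. For large $N$ we thus obtain a bounded solution of \eqref{E:LIN} with density bounded away from zero, equal to
$A^0$ for $|\xi|>N$. We add $R_1^{-3/2}S_{R_1}$, with $R_1>N$ large. By \eqref{E:STRICT} we then have $\UU\ge F(V)$ everywhere.

\step2 Now we add $\ep S_R$, choosing first $R>R_1$ large and then $\ep$ small. The result is uniformly strict on $B_R$ and equals
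$A^0$ outside. The bounded function $z:=H-\theta H^0$ is supported in $\overline{B_R}$, and $\int|z|\,d\xi\le C$ with $C$ independent
of $R$. With $q:=\theta q^0+\xi z+q_1(\xi)$, identity \eqref{E:SS} gives
\[
 t(\partial_tH+\dv q)=-\theta\mu+(q^0-\xi H^0)\cdot\nabla\theta+2z+\nabla_\xi\cdot q_1 .
\]
Consider the measure $\mu':=1_{B_{R-1}}\theta\mu-(q^0-\xi H^0)\cdot\nabla\theta-2z$. For large $R$ its total mass is positive. Its
singular part lives on segments. Subtracting the divergence of piecewise linear fields normal to these segments, we spread it over
thin rectangles in $B_R$. For the remaining bounded function we solve a Neumann problem in $B_R$, whose solution is $C^1$ up to the
boundary. This gives a bounded field $q_1$, supported in $\overline{B_R}$ and continuous off a closed null set, with
\[
 \nabla_\xi\cdot q_1=\mu'-\frac{\mu'(B_R)}{|B_R|}1_{B_R}\le\mu'\quad\text{in }\R^2 .
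\]
Thus $\partial_tH+\dv q\le0$, and we have constructed a fan on $\R^2$.

Proposition~\ref{P:CI} yields infinitely many bounded solutions of \eqref{E:IEE} and \eqref{E:ED} for $t>0$. They equal $\bar V$ at
distance greater than $Ct$ from the interfaces. Therefore the datum and its energy are attained in $L^1_{\mathrm{loc}}$, and the weak
forms hold with their initial terms.
\end{proof}

\end{document}
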